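\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,slashed,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\slashed{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}

\begin{document}
\title[Polynomial bounds for nodal sets of spinors]{Polynomial bounds for the nodal set of solutions to Dirac equations}
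\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the nodal set of a spinor satisfying $|\D\psi|\le W|\psi|$, for Dirac operators with Lipschitz coefficients. Its $r$-neighborhood has volume at most $Cr^2$, where $C$ is polynomial in $W$ and in the doubling index. This gives polynomial bounds for eigenspinors, and for singular and critical sets of scalar elliptic equations with Lipschitz coefficients, where the known bound was exponential. We also show that in dimension $n\ge3$ the exponent must be strictly larger than two, even for small smooth potentials. In particular, Lin's quadratic conjecture fails for equations with smooth lower order terms.
\end{abstract}
\maketitle

{\footnotesize
\emph{Keywords}: Dirac equation, nodal set, Minkowski content, singular set, frequency function.

\medskip
\emph{2020 MSC}: 58J05, 35J46, 35B60.}

\section{Introduction}

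This paper is about the size of the nodal set $\cZ(\psi)=\{\psi=0\}$ of a solution to
\begin{equation}\label{eq:V}
\D_g\psi=V(\psi)
\end{equation}
on a connected spin manifold $(M^n,g)$, where $V$ is fiber-preserving, locally Lipschitz near the zero section, and $V(0)=0$. For smooth $V$, B\"ar \cite{B97,B99} proved that $\cZ(\psi)$ has locally finite $\cH^{n-2}$ measure. Geometric nonlinearities such as $|\psi|^{2/(n-1)}\psi$ are often not smooth, see \cite{BMW}. Borrelli and Wu \cite[Theorem 1.1]{BW} showed that for Lipschitz $V$ the Hausdorff dimension of $\cZ(\psi)$ is still at most $n-2$, and left open whether its measure is locally finite.

We prove that it is, and we determine how it can grow with the doubling index: at most polynomially, but faster than quadratically.

\subsection{Dirac equations and singular sets}

The problem contains a well studied scalar one. If
\begin{equation}\label{eq:scalar}
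\operatorname{div}(a\nabla u)+b\cdot\nabla u+cu=0,
\end{equation}
with $a$ Lipschitz, symmetric and uniformly elliptic and $b,c$ bounded, then $(u,\nabla u)$ solves a Dirac equation with bounded potential. Its nodal set is the singular set $\mathcal S(u)=\{u=0,\ \nabla u=0\}$. Lin \cite[Conjecture 2]{Lin} conjectured that $\cH^{n-2}(\mathcal S(u)\cap B_{1/2})\le CN^2$ when the frequency of $u$ is at most $N$; see also \cite[Conjecture 1]{FGJW}.

\subsubsection*{Non-analytic coefficients}
After \cite{CNV}, Naber and Valtorta \cite{NV} bounded the volume of the $r$-neighborhood of $\mathcal S(u)$ by $C^{N^2}r^2$. Volume estimates under a doubling assumption have since been obtained for H\"older and Dini coefficients \cite{HJ,JW}. To our knowledge no polynomial bound was known, even for smooth coefficients. In codimension one, a polynomial bound for nodal sets is due to Logunov \cite{Log}.

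\subsubsection*{Harmonic functions}
For the Euclidean Laplacian, Shen and Zhuge \cite{SZ} recently proved the bound $CN^2\log^2(2+N)$ for the critical set. Foster, Greilhuber, Jiang and Wang \cite{FGJW} then obtained the sharp bound $CN^2$. Both proofs rely on analyticity.

\subsection{Main results}

Let $n\ge2$ and let $\cD=\sum_j\gamma_j(x)\p_j$ on $B_2\subset\R^n$, where the $\gamma_j$ are real $m\times m$ matrices with
\begin{equation}\label{eq:cliff}
\gamma_i^T\gamma_j+\gamma_j^T\gamma_i=2g^{ij}I,\qquad \Lambda^{-1}\le (g^{ij})\le\Lambda,\qquad \operatorname{Lip}(\gamma_j)\le\Lambda .
\end{equation}
In a local orthonormal trivialization, the Dirac operator of any Dirac bundle has this form up to a bounded term of order zero. The \emph{doubling index} of $\psi$ is
\[
\cN(\psi)=\log\big(\|\psi\|_{L^2(B_2)}/\|\psi\|_{L^2(B_1)}\big).
\]

\begin{thm}\label{thm:main}
There are $A=A(n,m)$ and $C=C(n,m,\Lambda)$ with the following property. If $\psi\in W^{1,2}_{\rm loc}\cap L^2(B_2,\R^m)$ is nonzero and $|\cD\psi|\le W|\psi|$ for a constant $W$, then
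\[
\vol\{x:\dist(x,\cZ(\psi)\cap B_1)<r\}\le C\,(1+\cN(\psi)+W)^A\,r^2,\qquad 0<r\le1 .
\]
In particular $\cH^{n-2}(\cZ(\psi)\cap B_1)\le C(1+\cN(\psi)+W)^A$.
\end{thm}

\begin{cor}\label{cor:mfd}
The nodal set of a nontrivial $C^1$ solution to \eqref{eq:V} has locally finite $(n-2)$-dimensional upper Minkowski content and Hausdorff measure.

If $M$ is closed, $\psi\not\equiv0$ and $|\D_g\psi|\le W|\psi|$, then the $r$-neighborhood of $\cZ(\psi)$ has volume at most $C(M,g)(1+W)^{A(n)}r^2$. This applies to eigenspinors with $W=|\lambda|$.
\end{cor}

\begin{cor}\label{cor:scalar}
If $u\not\equiv0$ solves \eqref{eq:scalar} in $B_2$, then the $r$-neighborhood of $\mathcal S(u)\cap B_1$ has volume at most $C(1+\cN(u,\nabla u))^{A(n)}r^2$ for $r\le1$. Here $C$ depends only on $n$ and the bounds on the coefficients. If $c=0$ and $u$ is nonconstant, the same holds for the critical set, with $\cN(\nabla u)$.
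\end{cor}

In view of Lin's conjecture and of \cite{FGJW}, one would like to take $A=2$. This is impossible.

\begin{thm}\label{thm:counter}
There is $\eps_0>0$ with the following property. For every $n\ge3$ and all large $\tau$ there are $u,b,c\in C^\infty(\overline{B_2})$ such that
\[
\Delta u=b\cdot\nabla u+cu,\qquad \cN(u,\nabla u)\le C\tau,\qquad \cH^{n-2}(\mathcal S(u)\cap B_{1/2})\ge\tau^{2+\eps_0},
\]
and $b,c\to0$ in $C^\infty(\overline{B_2})$ as $\tau\to\infty$. There are also Euclidean spinors with $\D\psi=V\psi$, $\cN(\psi)\le C\tau$ and $\cZ(\psi)=\mathcal S(u)$, where the real-linear potentials $V$ tend to $0$ in $C^\infty(\overline{B_2})$.
\end{thm}

\begin{rmk}
By Proposition \ref{prop:order} and the almost monotonicity of Almgren's frequency \cite{GL}, the frequency of $u$ on interior balls of a fixed radius is $O(\tau)$. Hence Theorem \ref{thm:counter} disproves Lin's conjecture for \eqref{eq:scalar}.
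\end{rmk}

The proof of Theorem \ref{thm:main} follows the outline of \cite{NV}: points where the frequency is almost constant lie near $(n-2)$-planes, and one argues by induction on the frequency. The new feature is that each step lowers the frequency by a fixed \emph{factor}, as in \cite{Log}, at a cost independent of the frequency. For this we use a Gaussian frequency in the spirit of \cite{Poon}, together with a convexity property and an uncertainty inequality which are uniform in its size. The summation over scales is an elementary substitute for the theorems of Jones \cite{Jones} and Naber--Valtorta \cite{NV2}.

Theorem \ref{thm:counter} was prompted by the counterexamples \cite{O1,O2} to Yau's upper bound. We do not claim as new its general scheme, namely corrugating a growth profile and realizing it by a random sum of local solutions. It draws on H\"ormander's localized solutions \cite{Hor} and Meshkov's gluing \cite{Mesh}, and to our understanding it also underlies \cite{O1,O2}. No result of these works is used.

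Two questions remain open. We do not determine the best exponent $A$. Also, our examples need lower order terms, so they do not decide the quadratic bound for eigenspinors of a fixed smooth metric.

\subsection{Organization of the paper}
Section \ref{sec:prel} contains a Rellich formula and a bound on the vanishing order. The frequency function is studied in Section \ref{sec:freq} and is used in Section \ref{sec:flat} to prove flatness estimates. These are summed over all scales in Section \ref{sec:pack}. Section \ref{sec:off} treats zeros lying away from a flat piece of the nodal set. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:vol}. Theorem \ref{thm:counter} is proved in Section \ref{sec:counter}, which is independent of the rest.

\section{Preliminaries}\label{sec:prel}

Until Section \ref{sec:vol}, $\psi$ is as in Theorem \ref{thm:main}. We write $\cZ=\cZ(\psi)$ and $k=n-2$. We may assume $n\ge3$: for $n=2$, add a variable and consider $(\psi,0)$, with the matrices $\left(\begin{smallmatrix}0&\gamma_j^T\\ \gamma_j&0\end{smallmatrix}\right)$, $j=1,2$, and $\operatorname{diag}(I,-I)$.

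We use the standard estimate $\|\nabla f\|_{L^2}\le C\|\cD f\|_{L^2}+C\|f\|_{L^2}$ for compactly supported $f$, and the interior $W^{1,q}$ estimates. Thus $\psi$ is continuous. If $x\in\cZ$ and $s(W+\Lambda)$ is small, the interior sup estimate for $\psi-e$ gives
\begin{equation}\label{eq:zero}
|e|^2\le C\fint_{B_s(x)}|\psi-e|^2\qquad\text{for every }e\in\R^m .
\end{equation}

\subsection{A Rellich type formula}
Let $D=\sum\gamma_j\p_j$ have constant coefficients with $g=I$, so that $\Delta=(\sum\gamma_j^T\p_j)D$. For a smooth vector field $Y$, a smooth matrix function $Q$ and $f\in C_c^\infty$,
\begin{equation}\label{eq:rellich}
\Big|\int\Delta f\cdot(\p_Yf+Qf)\Big|\le C\int|Df|\big((|\nabla Y|+|Q|)|\nabla f|+|\nabla Q||f|\big).
\end{equation}
Indeed, the integral equals $-\int Df\cdot D(\p_Yf+Qf)$, and the only term with second derivatives is $-\int Df\cdot\p_YDf=\frac12\int\operatorname{div}Y\,|Df|^2$. The formulas we derive from \eqref{eq:rellich} contain only first derivatives, so they extend to $W^{1,2}$ by density.

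\subsection{The vanishing order}

\begin{prop}\label{prop:order}
There is $C=C(n,m,\Lambda)$ such that, with $\bar N=C(1+\cN(\psi)+W^2)$,
\[
\|\psi\|_{L^2(B_r(x))}\ge r^{\bar N}\|\psi\|_{L^2(B_2)}\qquad\text{for }x\in B_{5/4},\ r\le1/2 .
\]
\end{prop}

\begin{proof}
Move the center to $0$ and assume $g(0)=I$. Put $s=\log|x|$ and $\vartheta=g^{ij}x_ix_j/|x|^2$. Then $\vartheta^{-1}x_i\gamma_i^T\cD=\p_Y-B$, where $B=S_j\p_j$ and
\[
Y^j=\vartheta^{-1}g^{ij}x_i,\qquad S_j=\vartheta^{-1}x_i(g^{ij}I-\gamma_i^T\gamma_j).
\]
The $S_j$ are skew, $x_jS_j=0$ and $\p_Ys=1$. Moreover,
\[
\p_j(|x|^{-n}Y^j)=O(|x|^{1-n}),\qquad \p_l\big(|x|^{-n}(Y^lS_j-Y^jS_l)\big)=O(|x|^{2-n}),
\]
because both expressions vanish for constant coefficients.

Let $\varphi=\tau(s-e^{s/2})$ with $\tau\ge1$, let $f$ be supported in $B_{r_1}\setminus\{0\}$ with $r_1$ small, and put $v=e^{-\varphi}f$. Set
\[
Pv=e^{-\varphi}(\p_Y-B)f=\p_Yv+(\varphi'-B)v .
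\]
Norms are taken in $L^2(|x|^{-n}dx)$. For a constant skew matrix $S$ one has $2S\p_jv\cdot\p_lv=\p_l(S\p_jv\cdot v)-\p_j(S\p_lv\cdot v)$. Integrating by parts therefore gives
\[
\|Pv\|^2\ge2\ip{\p_Yv,(\varphi'-B)v}\ge\tfrac\tau4\||x|^{1/4}v\|^2-C\tau\||x|^{1/2}v\|^2-C\||x|^{3/2}\nabla v\|\,\||x|^{1/2}v\| .
\]
By ellipticity, $\||x|^{3/2}\nabla v\|\le C\|Pv\|+C\tau\||x|^{1/2}v\|$. For small $r_1$ we conclude that
\[
\tau\||x|^{1/4}e^{-\varphi}f\|^2\le C\||x|e^{-\varphi}\cD f\|^2 .
\]

Apply this to $\chi\psi$, where $\chi=1$ on $r\le|x|\le r_1/2$ and $\chi=0$ on $B_{r/2}$. For $\tau\ge C(1+W^2)$ the potential is absorbed. In the original coordinates we obtain, for some $r_2>0$ and all $r\le r_2/2$,
\[
\|\psi\|_{L^2(B_{r_2}(x))}\le r^{-C\tau}\|\psi\|_{L^2(B_r(x))}+e^{-\tau/4}\|\psi\|_{L^2(B_2)} .
\]
Normalize $\|\psi\|_{L^2(B_2)}=1$. If the left side is at least $e^{-M}$, it follows that $\|\psi\|_{L^2(B_r(x))}\ge r^{C(1+M+W^2)}$. The hypothesis holds at one center with $M=\cN(\psi)+C$, and it propagates along chains of boundedly many balls.
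\end{proof}

\subsection{Conventions}
We enlarge $\bar N$ so that it exceeds $W$ and a large constant depending on $n,m,\Lambda$. We put $t_0=\bar N^{-C_0}$ with $C_0=C_0(n,m)$ large. Multiply $\psi$ by a cutoff equal to $1$ on $B_{3/2}$. Fix $o\in B_1$ and change coordinates linearly so that $g(o)=I$.

All centers below lie in $B(o,t_0^{1/4})$, where $g$ is as close to $I$ as we wish. From now on, constants depend only on $n$ and $m$.

\section{A Gaussian frequency function for spinors}\label{sec:freq}

Let $\mu^p_{x,t}$ be the Gaussian probability measure with mean $x$ and covariance $t\,(g^{ij}(p))$, and set
\[
F^p(x,t)=\log\int|\psi|^2d\mu^p_{x,t},\qquad N^p(x,t)=t\p_tF^p(x,t).
\]
We always assume $t\le t_0$ and $|x-p|\le t^{1/2-1/100}$. This allows $|x-p|\le\bar N^2\sqrt t$. The symbol $\approx$ means equality up to an error of at most $t^{1/3}$.

\subsection{Differential identities}
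The \emph{normalized variables} at $(p,x,t)$ are affine coordinates $y$ in which $\mu^p_{x,t}$ is the standard Gaussian $\mu$. In these variables we scale $\psi$ so that $\|\psi\|=1$, where $\|\cdot\|$ and $\ip{\cdot,\cdot}$ refer to $L^2(\mu)$. We write $\EE$ for expectation with respect to $|\psi|^2d\mu$, and $D$ for the operator frozen at $p$. Subscripts on $F$ are derivatives of $F^p$ with respect to the center, and a dot is $t\p_t$. Put
\[
\cE=y\cdot\nabla,\qquad X=\cE\psi-N^p\psi,\qquad Y_j=(y_j-F_j)\psi .
\]
Since $N^p=\ip{\psi,\cE\psi}$, differentiation under the integral gives the exact identities
\begin{equation}\label{eq:exact}
\begin{gathered}
F_j=\EE y_j=2\ip{\psi,\p_j\psi},\qquad F_{ij}+\delta_{ij}=\ip{Y_i,Y_j},\qquad \p_jN^p=\ip{X,Y_j}-\tfrac12F_j,\\
2N^p=\Delta F^p+|\nabla F^p|^2=\EE|y|^2-n .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:id}
We have $F^p\approx F^x$ and $N^p\approx N^x$ at $(x,t)$. In normalized variables,
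\begin{gather}
\dot N^p\approx\|X\|^2,\qquad\|\nabla\psi\|^2\approx N^p,\label{eq:mono}\\
|F_1|\le2\|X\|\sum_{j\ge2}\|Y_j\|+t^{1/3},\label{eq:unc}\\
\sum_{l\ge0}|l-N^p|\,\|\psi_l\|^2\le\|X\|+t^{1/3},\label{eq:herm}
\end{gather}
where $\psi_l$ is the Hermite component of degree $l$.
\end{lemma}

\begin{proof}
Write $\sigma=1/100$. Proposition \ref{prop:order} gives $e^{F^p}\ge t^{2\bar N}\|\psi\|_{L^2}^2$. Hence the region $|y|>t^{-\sigma}$ contributes $O(t^{10})$ to all the normalized integrals below. On its complement, the ratio of the densities of $\mu^p_{x,t}$ and $\mu^x_{x,t}$ is $1+O(t^{1/2-4\sigma})$. With \eqref{eq:exact}, this proves the first claim.

The elliptic estimate, applied to a cutoff of $e^{-|y|^2/4}\psi$, gives $\|\nabla\psi\|\le Ct^{-\sigma}$. Also $|D\psi|\le t^{1/2-2\sigma}(|\psi|+|\nabla\psi|)$ for $|y|\le t^{-\sigma}$. Therefore
\[
\|(1+|y|)^3D\psi\|\,(1+\|\nabla\psi\|)\le t^{1/2-10\sigma},
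\]
and by \eqref{eq:rellich} every term below that contains $\Delta\psi$ is negligible.

We have $\dot N^p=\frac12\|\cE\psi\|^2+\frac12\ip{\psi,\cE^2\psi}-(N^p)^2$. The operator $\cE-\Delta$ is symmetric, $\Delta\cE=(\cE+2)\Delta$, and $\cE^*=|y|^2-n-\cE$. Hence
\[
\ip{\psi,\cE^2\psi}-\|\cE\psi\|^2=\ip{\Delta\psi,(|y|^2-n+2)\psi-2\cE\psi},
\]
which proves the first part of \eqref{eq:mono}.

Next, $\ip{\cE\psi,\phi}-\sum_ll\ip{\psi_l,\phi_l}=\ip{\Delta\psi,\phi}$, and the right side is at most $C\|(1+|y|)D\psi\|(\|\phi\|+\|\nabla\phi\|)$ in absolute value. Taking $\phi=\psi$ completes \eqref{eq:mono}. Taking $\phi=\sum\operatorname{sgn}(l-N^p)\psi_l$ gives \eqref{eq:herm}.

Finally, for $j\ge2$ the matrix $J_j=\gamma_1^T\gamma_j$ is skew and orthogonal, and $\p_1\psi+\sum_{j\ge2}J_j\p_j\psi=\gamma_1^TD\psi$. Integration by parts and skewness give
\[
\ip{\Delta\psi,J_jY_j}=\ip{\psi,J_j\p_j\psi}+\ip{X,J_jY_j}.
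\]
Summing over $j$, we get $F_1\approx2\sum_{j\ge2}\ip{X,J_jY_j}$, and \eqref{eq:unc} follows.
\end{proof}

Define
\[
F(x,t)=F^x(x,t),\qquad N(x,t)=N^x(x,t)+t^{1/5}.
\]
By \eqref{eq:mono}, $N(x,\cdot)$ is increasing. Its increment over an interval is called its \emph{drop}. The drop over $[t/2,t]$ is at least $t^{1/4}$, so the errors in Lemma \ref{lem:id} are always dominated by the drop. We use this without further mention.

\begin{lemma}\label{lem:bounds}
There is $c_1\in(0,1)$ such that the following hold.
\begin{itemize}
\item[(i)] $N(x,t)\le\bar N^2$, and $N(x,t)\ge c_1$ if $x\in\cZ$.
\item[(ii)] Let $c_1\le N_0\le\bar N^2$, $N(p,4t)\le N_0$ and $|x-p|\le10\sqrt{N_0t}$. Then $N^p(x,t)\le CN_0$ and $|\nabla F^p(x,t)|\le C\sqrt{N_0/t}$.
\end{itemize}
\end{lemma}

\begin{proof}
The lower bound on $e^{F}$ gives $\EE|y|^2\le C\bar N\log(1/t)$, so $N(x,t_0)\le\bar N^2$. Let $e=\int\psi\,d\mu$. The Gaussian Poincar\'e inequality and \eqref{eq:mono} give $\|\psi-e\|^2\le N(x,t)$. If $x\in\cZ$, then \eqref{eq:zero} yields $1=|e|^2+\|\psi-e\|^2\le CN(x,t)$.

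For (ii), use $\mu^p_{x,2t}\le Ce^{CN_0}\mu^p_{p,4t}$ and $\mu^p_{p,t/2}\le Ce^{CN_0}\mu^p_{x,t}$. They give $F^p(x,2t)-F^p(x,t)\le CN_0$, so $N^p(x,t)\le CN_0$ by \eqref{eq:mono}. Finally, $t|\nabla F^p|^2\le C\,\EE|y|^2\le CN_0$.
\end{proof}

\subsection{Convexity along lines}
Let $|\cdot|_x$ be the norm of the metric $g(x)$, and define
\[
G_{x,t}(u)=F^x(x+u,t)-F^x(x,t)+\frac{|u|_x^2}{t},\qquad L_\varrho(x,t)=-\min_{|u|\le\varrho}G_{x,t}(u)\ge0 .
\]
By \eqref{eq:exact}, $G_{x,t}$ is convex. Thus $G_{x,t}(u)\ge\xi\cdot u$, where $\xi=\xi_{x,t}=\nabla G_{x,t}(0)$.

\begin{lemma}\label{lem:convex}
Let $K>1$, and let $d$ be the drop of $N(x,\cdot)$ over $[t/K,Kt]$. If $u(\cdot)$ is an affine function of time, then
\begin{equation}\label{eq:convex}
2G_{x,t}(u(t))\le G_{x,t/K}(u(t/K))+G_{x,Kt}(u(Kt))+d\log K .
\end{equation}
Consequently, if $d$ is the drop over $[t/K,K^2t]$ and $|u|,\varrho\le\bar N^2\sqrt t$, then
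\begin{gather}
L_\varrho(x,Kt)\le2L_\varrho(x,t)+d\log K,\label{eq:temper}\\
G_{x,t}(u)\ge-\tfrac4K|\xi\cdot u|-3d\log K .\label{eq:slope}
\end{gather}
\end{lemma}

\begin{proof}
Let $v=\dot u=\ddot u$. In normalized variables at $(x,x+u(t),t)$, \eqref{eq:exact} and \eqref{eq:mono} give
\[
(t\p_t)^2\big[F^x(x+u(t),t)\big]=\dot N^x+2v\cdot\nabla N^x+F_{ij}v_iv_j+F_jv_j\approx\|X+v_jY_j\|^2-|v|^2 .
\]
Also $(t\p_t)^2(|u(t)|_x^2/t)\ge|v|^2$ in these variables. Hence $(t\p_t)^2[G_{x,t}(u(t))]\ge-\dot N(x,t)$, and \eqref{eq:convex} follows by integration.

Choosing $u(\cdot)$ to vanish at one endpoint, we obtain
\begin{equation}\label{eq:two}
\begin{aligned}
2G_{x,t}\big(\tfrac{1}{K+1}u\big)&\le G_{x,Kt}(u)+d\log K,\\
2G_{x,Kt}\big(\tfrac{K}{K+1}u\big)&\le G_{x,t}(u)+d\log K .
\end{aligned}
\end{equation}
The first inequality gives \eqref{eq:temper}. Together they give $4G_{x,t}(Ku/(K+1)^2)\le G_{x,t}(u)+3d\log K$, and \eqref{eq:slope} follows from $G_{x,t}(u')\ge\xi\cdot u'$.
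\end{proof}

\section{Flatness of the pinched set}\label{sec:flat}

Fix $N_0\in[c_1,\bar N^2]$. We call $x$ \emph{pinched at time $t$} if $N_0/2\le N(x,\cdot)\le N_0$ on $[t/16,16t]$, and we write $d_0(x,t)$ for the drop over this interval. The first lemma is useful when the drop is larger than one, the second when it is small.

\begin{lemma}\label{lem:S}
Let $x$ be pinched at time $t$, and let $M\ge\max\{1,\varrho^2/t,L_\varrho(x,t),d_0(x,t)\}$. Then $\Sigma=\{|u|\le\varrho:G_{x,t}(u)\le M\}$ lies within distance $CM\sqrt{t/N_0}$ of a $k$-dimensional linear subspace.
\end{lemma}

\begin{proof}
Normalize so that $x=0$, $t=1$ and $g(0)=I$. We may increase $M$ by a fixed factor, so we assume that $M$ is larger than a large constant. We may also assume that $M/N_0$ is small, since otherwise $\varrho\le CM/\sqrt{N_0}$. Put $h=M/\sqrt{N_0}$ and $\rho=\Gamma h$, with $\Gamma$ large.

The set $\Sigma$ is convex and contains $0$. If the conclusion fails, then by John's theorem $\Sigma$ contains an $(n-1)$-dimensional disc of radius $10\rho$, which we take orthogonal to $e_1$. Let $\Sigma'$ be its image under $u\mapsto u/5$.

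By \eqref{eq:two} with $K\le4$ and convexity, $G_{0,t'}\le CM$ on $\Sigma'$ for $t'\in[1/4,4]$. Since $G_{0,1}\ge-M$ there, \eqref{eq:convex} with constant $u$ also gives $G_{0,t'}\ge-CM$. By Lemma \ref{lem:bounds}(ii), $|\nabla F^0|\le C\sqrt{N_0}$. Hence
\begin{equation}\label{eq:box}
|F^0(u,t')-F^0(0,t')|\le CM\quad\text{for }u\in\Sigma'+[-2h,2h]e_1,\quad t'\in[1/4,4].
\end{equation}

We average over the concentric cylinder of half the size and over $\log t'\in[-1,1]$, against a smooth product bump. Denote this average by $[\,\cdot\,]$. Integrating by parts in \eqref{eq:box}, and using \eqref{eq:exact} and \eqref{eq:mono}, we get for $j\ge2$
\begin{gather*}
[N^0]\ge N_0/4,\qquad |[t'\Delta F^0]|\le CM/h^2=CN_0/M,\\
[\|X\|^2]\le CM,\qquad[\|Y_j\|^2]\le C+CM/\rho^2 .
\end{gather*}
The first line and \eqref{eq:exact} give $[|\nabla F^0|^2]\ge cN_0$, hence $[|\nabla F^0|]\ge c\sqrt{N_0}$. The second line and \eqref{eq:unc} give $[|F_1|]\le C(\sqrt M+M/\rho)$. The same bound holds pointwise for $F_j$ with $j\ge2$, by \eqref{eq:box} and the convexity of $G_{0,t'}$. Thus $c\le C(\sqrt{M/N_0}+1/\Gamma)$, a contradiction.
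\end{proof}

\begin{lemma}\label{lem:Q}
For every $l$ there are $c_0\in(0,c_1)$ and $C$ with the following property. Let $x_0,\dots,x_l$ be pinched at time $t$, with mutual distances at most $\varrho\le\sqrt{c_0t}$. Suppose that $d_0(x_i,t)\le d\le c_0$ and $L_\varrho(x_i,t')\le c_0$ for all $i$ and all $t'\in[t,4t]$. Then the points lie within distance $C\sqrt{dt/N_0}$ of a $k$-plane.
\end{lemma}

\begin{proof}
Freeze the metric at $p=x_0$. By \eqref{eq:mono} there is $t'\in[t,4t]$ such that $\|X\|^2\le Cd$ at every $(x_i,t')$. By \eqref{eq:herm}, each $N^p(x_i,t')$ is within $C\sqrt d$ of an integer.

The bound on $L_\varrho$ gives $|F^p(x_i,\cdot)-F^p(x_0,\cdot)|\le Cc_0$ on $[t,4t]$, and hence $|N^p(x_i,t')-N^p(x_0,t')|\le Cc_0$. So, for small $c_0$, all these integers equal one integer $\ell$. It satisfies $\ell\ge1$ and is comparable to $N_0$.

Use normalized variables at time $t'$, centered at the barycenter of the $x_i$. Let $R_i=e^{x_i\cdot y-|x_i|^2/2}$ be the density of the Gaussian centered at $x_i$ with respect to $\mu$. The bound on $L_\varrho(x_i,t')$ gives $\EE R_i\le C$. Moreover $\prod R_i\ge c$, and $\EE|y|^2\le C\ell$ by Lemma \ref{lem:bounds}(ii). By Chebyshev's inequality there is a set $\Omega$ with $\EE1_\Omega\ge1/2$ on which $R_i\ge c$ for all $i$ and $|y|^2\le C\ell$. Therefore
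\[
\int_\Omega|(y-x_i)\cdot\nabla\psi-\ell\psi|^2d\mu\le Cd,\qquad i=0,\dots,l .
\]
The quadratic form $Q(e)=\int_\Omega|\p_e\psi|^2d\mu$ thus satisfies $Q(x_i-x_0)\le Cd$ and $\tr Q\ge c\ell$. In any orthonormal basis, $|\p_1\psi|\le\sum_{j\ge2}|\p_j\psi|+|D\psi|$. Hence $Q$ has two eigenvalues larger than $c\ell$, and the claim follows.
\end{proof}

\section{A packing estimate}\label{sec:pack}

\subsection{Nets and weights}
We choose a large constant $K$, and then a small constant $\eps$. In this section $C$ is independent of both. Let $T\le t_0$, and let $E\subset\cZ$ be a finite set with
\[
N(x,T)\le N_0\ \text{ on }E,\qquad \diam E\le r_0=\sqrt{\eps N_0T}.
\]
Fix $J\ge0$ and put $\lambda=1/100$, $r_j=\lambda^jr_0$, $\varrho_j=200r_{j-1}$ and $\tau_j=\eps r_j^2/N_0$. Define the decreasing sets
\[
E_j=\{x\in E:N(x,\tau_j)\ge(1-\eps)N_0\}\quad(0\le j\le J),\qquad E_{J+1}=\emptyset .
\]
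Let $d(x,t)$ be the drop over $[t/K^2,K^2t]$ if $K^2t\le T$, and let $d(x,t)=\infty$ otherwise. Lemma \ref{lem:Q} will be applied to boundedly many points, which fixes $c_0$. Put $q_0=\lambda^2c_0/4$.

For $x\in E_j$ define, with $\sup\emptyset=0$,
\begin{align*}
a_j(x)&=\sup\{q\in[q_0,N_0]:K^2d(x,\varrho_j^2/q)>q\},\\
q_j(x)&=\sup\{q\in[q_0,N_0]:K^2d(x,\varrho_j^2/q)>q\ \text{ or }\ L_{\varrho_j}(x,\varrho_j^2/q)>q\}.
\end{align*}
If $q\in[q_0,N_0]$ and $q>a_j(x)$, then $x$ is pinched at time $\varrho_j^2/q$. Let $e_j(x)=d(x,\varrho_j^2)$ if this is finite, and $e_j(x)=0$ otherwise. Set
\begin{equation}\label{eq:w}
w_j(x)=\frac1{N_0}\Big(a_j(x)+e_j(x)+\sum_{i=1}^j\lambda^{j-i}\big(N(x,\tau_{i-1})-N(x,\tau_i)\big)\Big).
\end{equation}
We put $w_j(x)=0$ if $x\notin E_j$ or $j<0$.

\begin{lemma}\label{lem:budget}
If $\eps$ is small in terms of $K$, then $\sum_jw_j(x)\le K^{-2}$, and $q_j(x)\le CK^{-2}N_0$ for $x\in E_j$.
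\end{lemma}

\begin{proof}
Let $j(x)$ be the last index with $x\in E_j$. All the finite drops involved are taken inside $[\tau_{j(x)},T]$, where the total drop is at most $\eps N_0$. This handles the last two terms in \eqref{eq:w}.

If $a_j(x)>0$, pick $q\ge a_j(x)/2$ with $K^2d(x,t)>q$, where $t=\varrho_j^2/q$. If $d(x,t)=\infty$, then $q\le CK^2\lambda^{2j}\eps N_0$, which is summable in $j$. Group the other indices according to the dyadic interval containing $t$. Within one group the numbers $q$ decay geometrically, so their sum is at most $2K^2$ times the drop over a $2K^2$-fold enlargement of that interval. These enlargements have overlap at most $C\log K$. Hence $\sum_ja_j(x)\le CK^3\eps N_0$, and the first claim follows.

If $q>a_j(x)$, then \eqref{eq:slope} and Lemma \ref{lem:bounds}(ii) give $L_{\varrho_j}(x,\varrho_j^2/q)\le CK^{-1}\sqrt{N_0q}+q/2$. This is at most $q$ when $q\ge CK^{-2}N_0$.
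\end{proof}

We construct nets $\cX_j\subset E_j$ by descending induction, starting from $\cX_{J+1}=\emptyset$. Take a maximal $3r_j$-separated subset of $E_j$. Whenever one of its points is within $r_j/2$ of some $x'\in\cX_{j+1}$, replace it by a minimizer of $w_j$ on $E_{j+1}\cap\bar B(x',30r_{j+1})$. The resulting set $\cX_j$ is $r_j$-separated, and $E_j$ lies within $4r_j$ of it.

Net points are labelled by their level. For $x\in\cX_j$ we write $w(x)=w_j(x)$, $q(x)=q_j(x)$ and
\[
\cY(x)=(\cX_j\cup\cX_{j+1})\cap B(x,60r_j).
\]
Let $P_x$ be a $k$-plane minimizing the largest distance from the points of $\cY(x)$, and call this distance $\beta(x)r_j$.

We say that $x$ is \emph{full} if every point of $P_x\cap B(x,20r_j)$ is within $12r_{j+1}$ of $\cX_{j+1}$. In that case every such point is within $5r_j$ of $\cX_j$. Put $\chi(x)=0$ if $x$ is full, and $\chi(x)=1$ otherwise. For a function $f$ on the nets, write
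\[
\mathbf S(f)=\sum_j\sum_{x\in\cX_j}f(x)\,r_j^k .
\]

\begin{prop}\label{prop:pack}
For suitable $K$ and $\eps$ we have $\mathbf S(w+\beta^2+\chi)\le Cr_0^k$.
\end{prop}

\subsection{The flatness numbers}

\begin{lemma}\label{lem:beta}
We have $\beta\le C/K$ and $\mathbf S(\beta^2)\le C\mathbf S(w)+CK^{-2}\mathbf S(\chi)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We claim that
\begin{equation}\label{eq:beta}
\beta(x)^2\le C\max_{z\in\cY(x)}\big(w(z)+q(z)/N_0\big).
\end{equation}
Let $x\in\cX_j$, and let $\bar q$ be the maximum of $q(z)$ over $\cY(x)$.

If $\bar q>0$, take $q=2\lambda^{-2}\bar q\le N_0$ and $t=\varrho_j^2/q$. Every $z\in\cY(x)$ satisfies $L_{\varrho_{j+1}}(z,t)\le q$ and $d(z,t)\le q$. Hence $F(z,t)\le F(x,t)+Cq$, that is, $G_{x,t}(z-x)\le Cq$. Lemma \ref{lem:S} with $M=Cq$ gives $\beta(x)^2\le Cq/N_0$.

If $\bar q=0$, Lemma \ref{lem:Q} applies with $\varrho=\varrho_{j+1}$ and $t=\varrho_j^2/c_0$. Since $d_0(z,t)$ is at most the term $e$ in $N_0w(z)$, we again obtain \eqref{eq:beta}. With Lemma \ref{lem:budget}, this proves $\beta\le C/K$.

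\textbf{Step 2.} Let $x\in\cX_j$ be full, and now let $\bar q$ be the maximum of $q(z)$ over $\cX_j\cap B(x,30r_j)$. We claim that
\begin{equation}\label{eq:rec}
q(x)\le\max\{a_j(x),K^{-1/2}\bar q\}.
\end{equation}
Take $q\in[q_0,N_0]$ with $q>\bar q$. Put $t=\varrho_j^2/q$ and $\xi=\xi_{x,t}$, and let $u$ minimize $G_{x,t}$ on $\bar B_{\varrho_j}$. As in Step 1, for $z\in\cX_j\cap B(x,30r_j)$,
\[
\xi\cdot(z-x)\le G_{x,t}(z-x)\le Cq .
\]
By Lemma \ref{lem:S}, $u$ and all these vectors $z-x$ lie within $h=Cq\sqrt{t/N_0}$ of a $k$-dimensional subspace $\Pi$. Note that $|\xi|h\le Cq$.

We show that $|\xi\cdot u|\le Cq$. This is clear if $h>r_j/10$. Otherwise, fullness gives for each unit vector $e$ parallel to $P_x$ a point $z$ with $|z-x-19r_je|\le5.5r_j$. So the sine of the angle between $\Pi$ and $P_x$ is at most $1/3$. Consequently, for each unit $e'\in\Pi$ some $z$ satisfies $e'\cdot(z-x)\ge r_j$. Taking $e'$ in the direction of the projection $\xi_\Pi$, we get $|\xi_\Pi|r_j\le Cq+|\xi|h\le Cq$. Thus $|\xi\cdot u|\le|\xi_\Pi|\varrho_j+|\xi|h\le Cq$.

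Now \eqref{eq:slope} gives $L_{\varrho_j}(x,t)\le Cq/K$. By \eqref{eq:temper},
\[
L_{\varrho_j}(x,\Gamma t)\le Cq/K\le q/\Gamma\qquad\text{for }1\le\Gamma\le\sqrt K .
\]
Given $q'\in[q_0,N_0]$ with $q'>K^{-1/2}\bar q$, apply this with $q=\min\{N_0,\sqrt Kq'\}$, which exceeds $\bar q$. We obtain $L_{\varrho_j}(x,\varrho_j^2/q')\le q'$, and \eqref{eq:rec} follows.

\textbf{Step 3.} Sum \eqref{eq:rec} over the full points, and use Lemma \ref{lem:budget} at the others. By bounded overlap,
\[
\mathbf S(q)\le N_0\mathbf S(w)+CK^{-1/2}\mathbf S(q)+CK^{-2}N_0\mathbf S(\chi).
\]
We absorb the middle term and conclude by \eqref{eq:beta}.
\end{proof}

\subsection{An area comparison}
For $x\in\cX_j$ consider the truncated Voronoi cell
\[
V(x)=\{y:|y-x|=\dist(y,\cX_j)\le10r_j\}.
\]
With $x'$ ranging over $\cX_{j+1}$, define
\[
\mathsf a(x)=\cH^k(V(x)\cap P_x),\qquad \mathsf a(x,x')=\cH^k(V(x)\cap V(x')\cap P_x),
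\]
and $\mathsf h(x)=\mathsf a(x)-\sum_{x'}\mathsf a(x,x')$. Then $\mathsf a(x)$ is comparable to $r_j^k$. The number $\mathsf h(x)\ge0$ is the area of the part of $V(x)\cap P_x$ not covered by the cells of level $j+1$.

\begin{lemma}\label{lem:stab}
Let $x\in\cX_j$ and $\beta(x)\le\beta\le C/K$. Let $P$ be a $k$-plane within $\beta r_j$ of all points of $\cX_j\cap B(x,30r_j)$. Replacing $P_x$ by $P$ changes $\mathsf a(x)$ by at most $C(\beta^2+\beta\chi(x))r_j^k$. The same holds for $\mathsf a(x,x')$ and $\mathsf h(x)$, provided $P$ is also within $\beta r_j$ of all points of $\cX_{j+1}\cap B(x,30r_j)$.
\end{lemma}

\begin{proof}
Take $r_j=1$. Let $\theta_i\le\theta$ be the principal angles between $P$ and $P_x$. If $x$ is full, then $\theta\le C\beta$. The corresponding orthonormal bases satisfy $e_i'-e_i=\tan(\theta_i/2)(f_i+f_i')$, with unit vectors $f_i\perp P$ and $f_i'\perp P_x$.

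Let $I:P\to P_x$ be the isometry sending $e_i$ to $e_i'$ and the projection of $x$ to the projection of $x$. For each net point $z$ in question, $|(z-x)\cdot(e_i'-e_i)|\le C\beta\theta$. Hence, for $y\in P\cap B(x,11)$,
\[
|Iy-z|^2=|y-z|^2+O(\beta^2+\beta\theta).
\]
The regions being measured are defined by boundedly many conditions of the form $|y-z|\le10$, $|y-z|\le10\lambda$, or $|y-z|\le|y-z'|$ with $|z-z'|\ge\lambda$. So, after applying $I$, they differ only within distance $C(\beta^2+\beta\theta)$ of boundedly many spheres and hyperplanes of $P_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pack}]
Let $x'\in\cX_{j+1}$. Its cell is covered by the cells of level $j$. Choose $x_0\in\cX_j$ within $4r_j$ of $x'$. By Lemma \ref{lem:stab} we may first replace $P_{x'}$ by $P_{x_0}$ in $\mathsf a(x')$, and then replace $P_{x_0}$ by $P_x$ on each piece $V(x)\cap V(x')$. This gives
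\begin{equation}\label{eq:transport}
\mathsf a(x')\le\sum_{x\in\cX_j}\mathsf a(x,x')+\operatorname{err}(x'),\qquad\sum_{x'}\operatorname{err}(x')\le C\mathbf S(\beta^2)+CK^{-1}\mathbf S(\chi),
\end{equation}
where the last sum runs over all levels.

Suppose that $x\in\cX_j$ is not full. Then some $y\in P_x\cap B(x,20r_j)$ has $\dist(y,\cX_{j+1})\ge12r_{j+1}$ and $\dist(y,\cX_j)\le5r_j$. Indeed, either the projection of $x$ has this property, or there is a point where the first distance equals $12r_{j+1}$. The disc $P_x\cap B(y,r_{j+1})$ is covered by cells of level $j$ and misses those of level $j+1$. By Lemma \ref{lem:stab}, $\mathsf h(z)\ge cr_j^k$ for some $z\in\cX_j\cap B(x,26r_j)$. Thus
\begin{equation}\label{eq:holes}
\textstyle\sum_z\mathsf h(z)\ge c\,\mathbf S(\chi).
\end{equation}

For $x\in\cX_j$, let $y$ range over $E_j\cap\bar B(x,30r_j)$ and put
\[
w^*(x)=\min_yw_{j-1}(y),\qquad S(x)=\max_y\sum_{i\ge j-1}w_i(y).
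\]
Then $w^*\le S\le K^{-2}$. If $\mathsf a(x,x')>0$, then $B(x',30r_{j+1})\subset B(x,30r_j)$, so $S(x')\le S(x)-w^*(x)$. By \eqref{eq:transport}, the weighted areas $\mathsf A_j=\sum_{x\in\cX_j}\mathsf a(x)(1+KS(x))$ satisfy
\[
\mathsf A_{j+1}\le\mathsf A_j-\sum_{x\in\cX_j}\big(K\mathsf a(x)w^*(x)+\mathsf h(x)\big)+2\sum_{x'\in\cX_{j+1}}\operatorname{err}(x').
\]
Summing over $j$, and using $\mathsf A_0\le Cr_0^k$ and \eqref{eq:holes}, we obtain
\begin{equation}\label{eq:area}
K\mathbf S(w^*)+\mathbf S(\chi)\le Cr_0^k+C\mathbf S(\beta^2)+CK^{-1}\mathbf S(\chi).
\end{equation}

In the construction of $\cX_j$, a point which was not replaced is not full. A point $x$ which arose by replacement has $w(x)=w^*(x')$, and distinct $x$ have distinct $x'$. Hence $\mathbf S(w)\le C\mathbf S(w^*)+K^{-2}\mathbf S(\chi)$. Combining this with \eqref{eq:area} and Lemma \ref{lem:beta} proves the proposition for large $K$.
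\end{proof}

From now on $K$ and $\eps$ are fixed, and constants may depend on them.

\section{Zeros away from a flat sheet}\label{sec:off}

If $\psi$ grows like $\dist(\cdot,P)^\ell$ around a $k$-plane $P$, then zeros away from $P$ have frequency much smaller than $\ell$. We need this with a power gain.

\begin{prop}\label{prop:off}
There are $a,\kappa_0\in(0,1)$ with the following property. Let $p\in\cZ$, and measure distances with $g(p)$. Let $P$ be a $k$-plane at distance $R>0$ from $p$. Let $c_1/2\le\ell\le\bar N^2$, $100R^2/\ell\le t_0$ and $0<\kappa\le\kappa_0$. Suppose that, for some constant $F_0$,
\begin{equation}\label{eq:H}
|F(x,t)-\ell\log t-F_0|\le\kappa\ell\qquad\text{for }x\in P\cap B(p,\tfrac32R),\quad\tfrac1{100}\le\tfrac{\ell t}{R^2}\le100 .
\end{equation}
Then $N(p,\kappa^aR^2/\ell)\le C\kappa^a\ell$.
\end{prop}

\begin{proof}
Write $y=(z,w)\in\R^2\times\R^k$, with $P=\{z=0\}$ and $p=(z_0,0)$. Let $\delta=(c/(1+\ell))^{C_1}$, with $c$ small and $C_1$ large. By the choice of $t_0$, the errors in Lemma \ref{lem:id} are smaller than $\delta$.

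\smallskip
\noindent\textbf{Step 1.} We show that $\kappa\ell>\delta$. Suppose not, and rescale so that $R^2=2\ell$. Put $h=\delta^{1/8}$, $x_0=0$ and $x_i=he_i$, where $e_1,\dots,e_k$ is an orthonormal basis of $P$.

By \eqref{eq:H} and \eqref{eq:mono}, $|N^p(x_i,t)-\ell|\le C\delta$ for $t\in[1/4,4]$. So for some $t\in[1,1+1/(1+\ell)]$ we have $\|X\|^2\le C(1+\ell)\delta$ at all the points $(x_i,t)$. Use normalized variables at $(p,0,t)$. Then $R^2\in[\ell,2\ell]$ and $R^2=2\ell+O(1)$. By \eqref{eq:herm}, $\ell$ is close to an integer $l\ge1$, and $\|\psi-\psi_l\|^2\le\delta^{1/3}$.

On $\{|y|\le1/h\}$ the Gaussians centered at the $x_i$ are comparable. Subtracting the bounds for $(y-x_i)\cdot\nabla\psi-\ell\psi$ gives
\[
\int_{|y|\le1/h}|\nabla_w\psi|^2d\mu\le C(1+\ell)\delta h^{-2}.
\]
The rest of the integral is at most $C^{1+\ell}e^{-1/(4h^2)}$, by \eqref{eq:mono} at time $2t$. Hence $\|\nabla_w\psi\|^2\le\delta^{1/3}$.

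Let $\gamma_1,\gamma_2$ correspond to the variable $z$. Give $\R^m$ the complex structure $\gamma_1^T\gamma_2$, and regard $z$ as complex. The smallness of $D\psi$ then yields $\|\bar\p_z\psi\|^2\le C\delta^{1/3}$. Expand $\psi$ in products of complex Hermite polynomials in $z$ and Hermite polynomials in $w$. Since $\bar\p_z$ and $\p_{w_i}$ are annihilation operators for this basis, we find $\|\psi-z^le\|^2\le C\delta^{1/3}$ for some $e\in\R^m$.

By Stirling's formula, $|z_0^le|^2e^{-R^2/2}\ge cl^{-1/2}$. On the ball of radius $c'l^{-1/2}$ about $p$, with $c'$ small, we therefore have
\[
\fint|\psi-z_0^le|^2\le\big(Cc'^2+C(c')\,l^{(n+1)/2}\delta^{1/3}\big)|z_0^le|^2 .
\]
This contradicts \eqref{eq:zero}.

\smallskip
Thus $\ell\ge\kappa^{-1/(2C_1)}$. Replacing $\kappa$ by $\kappa^{1/(4C_1)}$, we may assume that $\kappa\ge\ell^{-1/2}$. Powers of $\ell$ are then absorbed in $e^{C\kappa\ell}$. Put $\sigma=\kappa^{1/11}$. It suffices to prove $N(p,\sigma R^2/\ell)\le C\sigma\ell$.

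\smallskip
\noindent\textbf{Step 2.} Rescale so that $R=1$, and multiply $\psi$ by a constant so that \eqref{eq:H} reads $F^p(x,t)=\ell\log(2\ell t)-\ell+O(\kappa\ell)$. Let $d\nu=|\psi|^2|z|^{-2\ell}dy$ and
\[
\Omega=\{\tfrac14\le|z|\le4,\ |w|\le1\},\qquad\Omega_0=\{\tfrac12\le|z|\le2,\ |w|^2\le C_2\kappa\}.
\]
We claim that, for $C_2$ large,
\begin{equation}\label{eq:nu}
\nu(\Omega)\le e^{C\kappa\ell},\qquad\nu(\Omega_0)\ge e^{-C\kappa\ell}.
\end{equation}
For the first bound, cover $\Omega$ by $\ell^C$ sets $\{||z|-\rho|\le1/\ell,\ |w-w'|\le1/\ell\}$. On each of them use $x=(0,w')$ and $t=\rho^2/(2\ell)$.

For the second, consider the probability measure proportional to $|\psi|^2e^{-\ell|y|^2}dy$. Vary the center and the time in \eqref{eq:H} by $\pm\sqrt\kappa$, in relative terms. This shows that $e^{\pm2\ell\sqrt\kappa w_i}$ and $e^{\pm\ell\sqrt\kappa(|y|^2-1)}$ have expectation at most $e^{C\kappa\ell}$. So $\Omega_0$ carries at least half of the mass. We conclude using $e^{-\ell|y|^2}\le e^{-\ell}|z|^{-2\ell}$.

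\smallskip
\noindent\textbf{Step 3.} We prove a Carleman estimate. Let $\mathcal G>0$ be the Green function of the annulus $\{1/4<|z|<4\}$ with pole $z_0$. Put $v=17-|z|^2-C_3\mathcal G$, with $C_3$ so large that $v\le-1$ for $1/2\le|z|\le2$. Note that $v\ge0$ in a fixed collar of the boundary of the annulus. On $\Omega'=\Omega\cap\{|z-z_0|\ge\sigma/4\}$ define
\[
\varphi=\log|z|+\sigma^{10}v(z)+\sigma^7|w|^2,\qquad\mathbf n=\nabla\varphi/|\nabla\varphi| .
\]
Then $\varphi$ is bounded in $C^4$, and $|\nabla\varphi|\ge c$.

Let $\mathbf n_z$ be the unit vector along $\nabla_z\varphi$, and let $\mathbf t$ be its rotation by a right angle in $\R^2$. We have $\mathbf n-\mathbf n_z=O(\sigma^7)$, $\varphi''(\mathbf n_z,\mathbf t)=O(\sigma^8)$ and $\varphi''(\mathbf t,\mathbf t)\ge1/20$. Hence, for every unit vector $\xi\perp\mathbf n$,
\[
\varphi''(\mathbf n,\mathbf n)+\varphi''(\xi,\xi)\le\Delta_z\varphi+C\sigma^{14}\le-2\sigma^{10}.
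\]
With $\vartheta=-\varphi''(\mathbf n,\mathbf n)-\sigma^{10}$, it follows that for all $\xi\in\R^n$
\[
\vartheta|\xi|^2-\varphi''(\xi,\xi)\ge\tfrac12\sigma^{10}|\xi|^2-C\sigma^{-10}(\xi\cdot\mathbf n)^2 .
\]

Let $f$ be supported in $\Omega'$ and put $\phi=e^{-\ell\varphi}f$. Then $e^{-\ell\varphi}\Delta f=\Delta\phi+\ell^2|\nabla\varphi|^2\phi+\mathcal A\phi$, where $\mathcal A=\ell(2\nabla\varphi\cdot\nabla+\Delta\varphi)$. In this step norms are in $L^2(dy)$. Integration by parts gives
\begin{multline*}
\int e^{-\ell\varphi}\Delta f\cdot(\mathcal A\phi-2\ell\vartheta\phi)=\|\mathcal A\phi\|^2+2\ell\int\big(\vartheta|\nabla\phi|^2-\varphi''(\nabla\phi,\nabla\phi)\big)\\
+2\ell^3\sigma^{10}\int|\nabla\varphi|^2|\phi|^2+O(\ell^2)\|\phi\|^2 .
\end{multline*}
Now $\|\mathcal A\phi\|^2\ge c\ell^2\|\p_{\mathbf n}\phi\|^2-C\ell^2\|\phi\|^2$, and $\ell\sigma^{10}\ge\sqrt\ell$ is large. So the right side is at least $c\ell\sigma^{10}(\|\nabla\phi\|+\ell\|\phi\|)^2$. By \eqref{eq:rellich}, the left side is at most $C\ell^2\|e^{-\ell\varphi}Df\|(\|\nabla\phi\|+\ell\|\phi\|)$. Therefore
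\begin{equation}\label{eq:carl}
\|e^{-\ell\varphi}\nabla f\|+\|e^{-\ell\varphi}f\|\le C\ell^2\|e^{-\ell\varphi}Df\| .
\end{equation}

\smallskip
\noindent\textbf{Step 4.} We show that $\nu(B_\sigma(p))\ge e^{-\sigma\ell}$. Apply \eqref{eq:carl} to $f=\chi_1(z)\chi_2(w)\psi$. The cutoff $\chi_1$ is supported in the annulus, vanishes for $|z-z_0|\le\sigma/4$, and equals $1$ outside the collar and outside $\{|z-z_0|\le\sigma/2\}$. The cutoff $\chi_2$ equals $1$ for $|w|\le\sigma/4$ and vanishes for $|w|\ge\sigma/2$. The potential and the variation of the coefficients contribute at most $\ell^{-3}(|f|+|\nabla f|)$ to $|Df|$, by the choice of $t_0$, and are absorbed.

On the support of $\nabla(\chi_1\chi_2)$ we have $\varphi\ge\log|z|$ outside $B_\sigma(p)$, and $\varphi\ge\log|z|-\sigma^9$ inside. On $\Omega_0\setminus B_\sigma(p)$ the cutoff equals $1$ and $\varphi\le\log|z|-\sigma^{10}/2$. Thus
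\[
e^{\sigma^{10}\ell}\,\nu(\Omega_0\setminus B_\sigma(p))\le\ell^C\big(\nu(\Omega)+e^{2\sigma^9\ell}\nu(B_\sigma(p))\big).
\]
Since $\kappa=\sigma^{11}$, this is incompatible with \eqref{eq:nu} if $\nu(B_\sigma(p))<e^{-\sigma\ell}$.

\smallskip
\noindent\textbf{Step 5.} Let $t=\sigma/\ell$. Step 4 gives $F(p,t)\ge-C\sigma\ell$. On $\Omega$ we have $|z|^{2\ell}e^{-|y-p|^2/(4t)}\le e^{4\sigma\ell}$, while outside $\Omega$ we have $e^{-|y-p|^2/(4t)}\le e^{-\ell|y|^2}$. By \eqref{eq:nu} and \eqref{eq:H}, $F(p,2t)\le C\sigma\ell$. By monotonicity, $N(p,t)\le C\sigma\ell$.
\end{proof}

\section{Volume estimate of the nodal set}\label{sec:vol}

\subsection{Perfect points}
We return to the setting of Section \ref{sec:pack}. Call $x\in\cX_j$ \emph{$l$-perfect} if $j\ge2l$ and every $z\in\cX_i\cap B(x,30r_j)$ with $j\le i\le j+l$ is full and satisfies $w(z)+\beta(z)^2\le\lambda^{6l}$. Each net point $z$ obstructs at most $C(l+1)$ points $x$, and the levels $j<2l$ contain at most $C\lambda^{-2ln}$ points. So Proposition \ref{prop:pack} gives
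\begin{equation}\label{eq:imperfect}
\mathbf S(1_{\{\text{not $l$-perfect}\}})\le C\lambda^{-Cl}r_0^k .
\end{equation}

\begin{lemma}\label{lem:perfect}
Let $x\in\cX_j$ be $l$-perfect, with $l\ge l_0$ and $l_0$ large. If $y\in E$, $|y-x|\le5r_j$ and $\dist(y,E_{j+1})>r_{j+1}$, then
\[
N(y,c\lambda^{al}r_j^2/N_0)\le C\lambda^{al}N_0 .
\]
\end{lemma}

\begin{proof}
Put $\kappa=\lambda^l$. We first show that every $p\in P_x\cap B(x,15r_j)$ is within $13\kappa r_j$ of $\cX_{j+l}$. Start from $x_j=x$. Suppose that $x_i\in\cX_i$, with $i<j+l$, satisfies
\[
|p-x_i|\le15r_i,\qquad\dist(p,P_{x_i})\le C(i-j)\kappa^3r_j .
\]
The last quantity is at most $r_{i+1}$. By fullness there is $x_{i+1}\in\cX_{i+1}$ with $|p-x_{i+1}|\le13r_{i+1}$. Both $P_{x_i}$ and $P_{x_{i+1}}$ are within $\kappa^3r_j$ of the points of $\cX_{i+1}\cap B(x_{i+1},30r_{i+1})$. As $x_{i+1}$ is full, the two planes are $C\kappa^3r_j$-close near $p$, and the induction continues.

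In particular $r_{j+1}/2\le\dist(y,P_x)\le5.1\,r_j$.

Let $z\in\cX_{j+l}\cap B(x,30r_j)$. By \eqref{eq:w}, the drop of $N(z,\cdot)$ over $[\tau_{j+l},\tau_{j-2l}]$ is at most $\kappa^3N_0$. If $t$ is comparable to $r_j^2/N_0$, this interval contains $[\kappa t,\kappa^{-2}t]$. Apply \eqref{eq:slope} with $1/\kappa$ in place of $K$, and recall that $|\xi|\le CN_0/r_j$. For two such points at distance at most $30\kappa r_j$ we get
\[
|F(z,t)-F(z',t)|\le C\kappa^2N_0 .
\]
Using chains of $C/\kappa$ points and Lemma \ref{lem:bounds}(ii), we see that $F(\cdot,t)$ oscillates by at most $C\kappa N_0$ on $P_x\cap B(x,15r_j)$ together with these net points.

At one fixed $z$ we have $F(z,t)=\ell\log t+F_0+O(\kappa^3N_0)$, with $\ell=N(z,r_j^2/N_0)\in[N_0/2,N_0]$. Hence \eqref{eq:H} holds at $p=y$ with $C\kappa$ in place of $\kappa$, and Proposition \ref{prop:off} applies.
\end{proof}

\subsection{Induction on the frequency}

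\begin{prop}\label{prop:count}
There is $A$ with the following property. Let $T\le t_0$, $N_0\le\bar N^2$ and $r\le R\le\sqrt{\eps N_0T}$. If $E\subset\cZ\cap B(o,\sqrt{t_0})$ is $r$-separated, $\diam E\le R$ and $N(\cdot,T)\le N_0$ on $E$, then
\[
\#E\le(2N_0/c_1)^A(R/r)^k .
\]
\end{prop}

\begin{proof}
If $N_0<c_1$, then $E$ is empty. So let $N_0\ge c_1$, and assume the statement for all $N'\le(1-\eps)N_0$. By subdivision, an $r$-separated set of zeros with diameter at most $CR'$, where $R'\ge r$, on which $N(\cdot,T')\le N'$, has at most
\begin{equation}\label{eq:IH}
C\Big(1+\frac{R'^2}{N'T'}\Big)^{n/2}(2N'/c_1)^A(R'/r)^k
\end{equation}
points. Here $C$ does not depend on $A$.

Decreasing $T$, we may assume $R=r_0$. Apply Section \ref{sec:pack}, with $J$ the last index such that $r_J\ge r$. The set $E\setminus E_0$ is estimated by \eqref{eq:IH} with $N'=(1-\eps)N_0$ and $T'=\tau_0$. For $y\in E_0$, let $j$ be the last index with $\dist(y,E_j)\le r_j$, and assign $y$ to a point $x\in\cX_j$ with $|x-y|\le5r_j$.

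Each $x\in\cX_J$ receives at most $C$ points. These $x$ are not full, so there are at most $C(R/r)^k$ of them.

For $x\in\cX_j$ with $j<J$, let $l(x)$ be the least $l\ge l_0$ such that $x$ is not $l$-perfect. The points assigned to $x$ are at distance more than $r_{j+1}$ from $E_{j+1}$.
\begin{itemize}
\item If $l(x)=l_0$, we use \eqref{eq:IH} with $R'=r_j$, $N'=(1-\eps)N_0$ and $T'=\tau_{j+1}$.
\item If $l(x)=l>l_0$, Lemma \ref{lem:perfect} lets us use \eqref{eq:IH} with $R'=r_j$, $N'=C\lambda^{al}N_0$ and $T'=c\lambda^{al}r_j^2/N_0$.
\end{itemize}
We take $l_0$ so large that $C\lambda^{al_0}\le1/2$. Summing with \eqref{eq:imperfect},
\[
\#E\le C\Big(2^{-A}+(1-\eps)^A+\sum_{l>l_0}\lambda^{-Cl}(C\lambda^{al})^A\Big)(2N_0/c_1)^A(R/r)^k .
\]
The first factor is less than $1$ when $A$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:bounds}(i), Proposition \ref{prop:count} applies with $T=t_0$ and $N_0=\bar N^2$. Cover $B_1$ by $Ct_0^{-n/2}$ sets on which it applies with $R=\sqrt{t_0}$. For $r\le\sqrt{t_0}$, it follows that an $r$-separated subset of $\cZ\cap B_1$ has at most $C\bar N^{C}r^{-k}$ points, with exponent depending only on $n$ and $m$. This gives the volume bound and the bound on $\cH^k$. For $r\ge\sqrt{t_0}$ the volume is trivially at most $Cr^2/t_0$.
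\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mfd}]
Near each zero, a solution of \eqref{eq:V} satisfies $|\D_g\psi|\le C|\psi|$. By Proposition \ref{prop:order}, the interior of $\cZ(\psi)$ is closed, hence empty. So Theorem \ref{thm:main} applies near every zero.

If $M$ is closed, fix a finite atlas and start from a chart carrying a definite fraction of $\|\psi\|_{L^2(M)}$. Applying Proposition \ref{prop:order} successively in overlapping charts gives $\cN(\psi)\le C(1+W^2)$ in all of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scalar}]
On the exterior algebra of $\R^n$, let $\gamma_j=\sum_l(a^{1/2})_{jl}(e_l\wedge{}-\iota_{e_l})$. Then \eqref{eq:cliff} holds with $g^{ij}=a^{ij}$. The form $\psi=(u+\sum_j\p_ju\,\gamma_j)1$ has norm comparable to $|u|+|\nabla u|$, and
\[
\cD\psi=-a^{ij}\p_{ij}u+O(|\nabla u|)=O(|\psi|).
\]
If $c=0$, omit the term $u$ from $\psi$.
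\end{proof}

\section{Failure of the quadratic bound}\label{sec:counter}

It suffices to construct $u$ for $n=3$, since we can then add variables. The notation of this section is independent of the previous ones. We first construct a profile $\Phi$, and then a function whose first jet has size roughly $e^\Phi$.

A smooth function $\phi$ is \emph{strict} at a point if $\nabla\phi\ne0$ there and $\nabla^2\phi$ has positive trace on some plane containing $\nabla\phi$. A function is \emph{admissible} if it is locally the maximum of one or two smooth functions, each of which is strict wherever it attains the maximum.

A \emph{cell} of $\phi$, of \emph{type} $\kappa\le1/10$ and \emph{amplitude} $\lambda>0$, is a ball $B_r(y)$ such that, for some unit vector $e$,
\[
\phi(y+rx)=\mathrm{const}+\lambda(e\cdot x+\kappa|x|^2),\qquad|x|<1 .
\]
Its \emph{energy} is $\lambda^2r$.

\subsection{The profile}

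\begin{lemma}\label{lem:corr}
For every $C_0$ there is $c>0$ with the following property. Let $\phi$ be smooth on $B_1$ and rotationally symmetric about a line at distance at least $2$ from $0$. Suppose that $|\nabla\phi|\ge1/C_0$, that $|\nabla\phi|+|\nabla^2\phi|\le C_0$, and that $\nabla^2\phi$ has trace at least $\kappa\in(0,1)$ on the meridian planes. Let $0<\kappa'\le c\sqrt\kappa$.

Then $\phi$ can be changed on a compact subset of $B_1$ into a smooth strict function with finitely many disjoint cells of type $\kappa'$, amplitudes at most $1/2$, and total energy at least $c$.
\end{lemma}

\begin{proof}
Let $S$ be the angle about the axis, multiplied by the distance from $0$ to the axis. Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. With $K$ large and $\ell=c(K)\sqrt\kappa$, put
\[
\tilde\phi=\phi+K\ell^2\chi\cos(S/\ell).
\]
Let $\Pi$ be the meridian plane through a point, and $\mathbf n$ its unit normal. As $S$ is constant on $\Pi$, the trace of $\nabla^2\tilde\phi$ on $\Pi$ is at least $\kappa-CK\ell^2$. By symmetry, the mixed entries of $\nabla^2\phi$ between $\mathbf n$ and $\Pi$ vanish. So those of $\nabla^2\tilde\phi$ are $O(K\ell)$, while $|\nabla^2\tilde\phi|\le CK$. Tilting $\Pi$ by an angle $O(K\ell)$, we get a plane containing $\nabla\tilde\phi$ on which the trace is at least $\kappa-CK^3\ell^2>0$. Thus $\tilde\phi$ is strict.

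There are at least $c\ell^{-3}$ disjoint balls $B_r(y)\subset B_{1/2}$, with $r=\ell/10$, on which $\cos(S/\ell)\le-1/2$. On each of them $\nabla^2\tilde\phi\ge cK\,\mathbf n\otimes\mathbf n-CI$, with constants independent of $K$. Add $C'\chi((x-y)/r)|x-y|^2$, with $1\ll C'\ll K$. The function remains strict, as one sees on a plane containing its gradient and $\mathbf n$. On $B_{r/2}(y)$ its Hessian is now between $4I$ and $CKI$.

Let $l$ be its affine Taylor polynomial at $y$, and let $\theta\in(0,1]$. On $B_{r/2}(y)$, take the regularized maximum with $l+r^2/16+\theta|x-y|^2$, at regularization scale $r^2/100$. This changes nothing for $|x-y|\ge r/3$. The result is strictly convex with nonzero gradient, and it equals the quadratic polynomial on a ball of radius $r'=c'(K)r$.

This ball is a cell of amplitude $r'|\nabla l|$, type $\theta r'/|\nabla l|$ and energy $r'^3|\nabla l|^2$. Choose $\theta$ so that the type is $\kappa'$, and sum over the balls.
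\end{proof}

A cell is rotationally symmetric about the line through its center parallel to $e$. Apply Lemma \ref{lem:corr} in a smaller ball away from this line. We obtain an absolute constant $c_*\le1/2$ such that a cell of type $\kappa$ can be made to contain cells of any given type at most $c_*\sqrt\kappa$, which retain a fraction $c_*$ of its energy.

Put $\kappa_*=c_*^4$ and $\phi_*=x_1+\kappa_*|x|^2$. For $\kappa\le\kappa_*$ we can pass from type $\kappa$ to type $\min\{\kappa^{3/4},\kappa_*\}$. So we reach type $\kappa_*$ after $O(\log\log(1/\kappa))$ steps, retaining a fraction $(\log(1/\kappa))^{-C}$ of the energy.

\begin{lemma}\label{lem:profile}
There is an admissible function $\phi_1$ on $B_3$, equal to $\phi_*$ outside $B_{3/8}$, with the following properties.
\begin{itemize}
\item[(i)] It has finitely many disjoint cells $B^i\subset B_{3/8}$ of type $\kappa_*$, with radii $r_i$ and amplitudes $\lambda_i\le1/2$, such that $\sum\lambda_i^\alpha r_i=1$ for some $\alpha>2$.
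\item[(ii)] There is a circle $\Gamma\subset B_{3/8}$ about the $x_1$-axis, disjoint from the closed cells, on which $\phi_1$ equals a constant $m_0$. Moreover $\phi_1>m_0$ near $\Gamma$ but off $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s$ be the distance to the circle $\{x_1=0,\ |x|=1/4\}$. For small $\kappa$, put $s_1=e^{-1/(4\kappa)}$. Choose a smooth radial subharmonic function $f$ on $\R^2$ such that
\[
f(s)=\log s\quad\text{for }s\ge\tfrac1{16},\qquad sf'(s)=\tfrac34+\kappa\log s\quad\text{for }s_1\le s\le\tfrac1{32}.
\]
Let $\chi=1$ on $[0,1/16]$, with support in $[0,1/8)$, and put $U=\phi_*+\mu\chi(s)f(s)$. For a small $\mu>0$ independent of $\kappa$, the function $U$ is strictly subharmonic on meridian planes. It has no critical points in $\{s_1\le s\le s_0\}$, where $s_0=\mu/100$.

For each dyadic $s\in[2s_1,s_0/2]$, take $c/s$ disjoint balls of radius $s/10$ centered at distance $s$ from the circle. After rescaling such a ball to $B_1$, the function $U/\mu$ satisfies the hypotheses of Lemma \ref{lem:corr}, with an absolute $C_0$ and with trace at least $\kappa/200$. So each ball yields cells of type $\kappa$ with total energy at least $c\mu^2s$. There are at least $c/\kappa$ dyadic values of $s$.

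Converting all these cells to type $\kappa_*$, we obtain
\[
\sum\lambda_i^2r_i\ge c\,\kappa^{-1}(\log(1/\kappa))^{-C}>1
\]
for small $\kappa$. This gives (i).

It remains to treat the critical points of $U$. We work in a meridian half-plane, with variable $\zeta$, and away from the balls just used. After a small perturbation, the critical points are nondegenerate. One of them is a local minimum, since the value of $U$ at $s=0$ is smaller than its values at $s=1/8$.

At a critical point $\zeta_1$ the Hessian has a unit eigenvector $e$ with eigenvalue $h>0$. Replace $U$ by $\max\{U^+,U^-\}$, where
\[
U^\pm=U\pm\delta\chi_1\,e\cdot(\zeta-\zeta_1),
\]
$\chi_1$ is a cutoff near $\zeta_1$, and $\delta$ is small. The only nearby critical point of $U^\pm$ is $\zeta_1\mp\delta e/h+O(\delta^2)$, and there $U^\pm<U^\mp$. So the resulting function is admissible. The local minimum remains strict, which gives (ii).
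\end{proof}

\subsection{Local harmonic functions}

\begin{lemma}\label{lem:patch}
Let $\phi$ be strict at $y$. On a ball about $y$ there is a smooth function $\theta$ with $\theta(y)=\phi(y)$ and $\theta\le\phi-c|x-y|^2$. For each $\lambda\ge1$ there are six harmonic functions $h_l$ on this ball such that
\[
|\nabla^jh_l|\le C_j\lambda^je^{\lambda\theta},
\]
and the $4\times6$ matrix of their first jets has least singular value at least $c\lambda^{-1}e^{\lambda\theta}$ at every point. The radius and the constants are locally uniform in $y$.
\end{lemma}

\begin{proof}
Take $y=0$, with $\nabla\phi(0)$ a positive multiple of $e_1$ and positive trace on the $(x_1,x_2)$-plane. Consider the M\"obius map
\[
\Psi(x)=\frac{x+\beta|x|^2e_1}{1+2\beta x_1+\beta^2|x|^2}.
\]
The Hessian of $\phi\circ\Psi$ at $0$ is $\nabla^2\phi(0)+2\beta|\nabla\phi(0)|\operatorname{diag}(-1,1,1)$. For large $\beta$ there is therefore a quadratic polynomial $Q$ in $z=x_1+ix_2$ such that $\phi\circ\Psi-\operatorname{Re}Q$ vanishes to second order at $0$, with positive definite Hessian.

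The real and imaginary parts of $e^{\lambda Q}$, $ze^{\lambda Q}$ and $x_3e^{\lambda Q}$ are harmonic, and they have the required jets relative to $e^{\lambda\operatorname{Re}Q}$. Transport them by the Kelvin transform associated with $\Psi^{-1}$, and put $\theta=\operatorname{Re}Q\circ\Psi^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
\textbf{Step 1.} Fix $\delta>0$ with $\alpha(1-\delta)>2$. Start from $\tau\phi_*$ on $B_3$, for which $B_1$ is a cell of amplitude $\tau$. In any cell of amplitude $\lambda\ge\tau^\delta$, replace the profile by the corresponding copy of $\lambda\phi_1$, and repeat in the new cells. After $O(\log\tau)$ generations we obtain a function $\Phi$ with $|\Phi|\le C\tau$. All cells have radius at least $\tau^{-C}$ and amplitude at least $c\tau^\delta$.

By Lemma \ref{lem:profile}(i), the terminal cells satisfy $\sum\lambda^\alpha r=\tau^\alpha$. So the sum of their radii is at least $\tau^{\alpha(1-\delta)}$. Each replaced cell contains a copy of $\Gamma$, whose length is comparable to the sum of the radii of its children. Hence these disjoint circles have total length at least $c\tau^{\alpha(1-\delta)}$.

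\smallskip
\noindent\textbf{Step 2.} Let $\mathcal K=\overline{B_{3/4}}\setminus\bigcup\frac34B^i$ and $\lambda_*=\min\lambda_i$. By Lemma \ref{lem:patch}, for each small $\eta>0$ we can choose finitely many functions $\theta_a$ and cutoffs $\chi_a$, supported in $B_1\setminus\bigcup\frac12\overline{B^i}$, such that:
\begin{itemize}
\item $\theta_a\le\phi_1$ on $\operatorname{supp}\chi_a$, and $\theta_a\le\phi_1-4\eta$ on $\operatorname{supp}\nabla\chi_a$;
\item near each point of $\mathcal K$, some $a$ has $\chi_a=1$ and $\theta_a\ge\phi_1-\eta\lambda_*$.
\end{itemize}
Indeed, we first fix the radius of the patches and $\eta$, and then take their centers sufficiently dense. We make the same choice for $\phi_*$ on $\overline{B_{3/4}}$, to be used in terminal cells, and for $\phi_*$ on $\overline{B_2}\setminus B_{3/4}$, to be used once.

In each cell of amplitude $\lambda$, take the copies of the functions $\chi_ah_l$ with parameter $\lambda$. Multiply them by the exponential of the additive constant of the cell, and by independent random coefficients, uniform in $[-1,1]$. We call these the \emph{random terms}. The \emph{exponent} of such a term is the copy of $\lambda\theta_a$ plus that constant.

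Only terms from adjacent generations meet at a given point. By the two properties above, a term whose cutoff is not locally equal to $1$ has exponent smaller, by at least $c\tau^\delta$, than the largest exponent at that point.

\smallskip
\noindent\textbf{Step 3.} After a translation along the axis, $\Gamma=\{x_1=0,\ x_2^2+x_3^2=\rho^2\}$. The polynomial
\[
H=x_1(x_2^2+x_3^2-\rho^2)-\tfrac23x_1^3
\]
is harmonic and vanishes on $\Gamma$, and its critical set is exactly $\Gamma$. Let $\chi_\Gamma$ be a cutoff equal to $1$ near $\Gamma$, supported in a thin solid torus $\mathcal T$ disjoint from the cells. We take $\eta$ so small that $\phi_1\ge m_0+10\eta$ on $\mathcal T\cap\{\chi_\Gamma\ne1\}$. Put $\mathcal T_0=\mathcal T\cap\{\phi_1<m_0+\eta\}$.

In each replaced cell, add the copy of $e^{\lambda(m_0+6\eta)}\chi_\Gamma H$, with the same constant factor as before. We call it the \emph{planted term}, with exponent $\lambda(m_0+6\eta)$ plus the constant of the cell. Multiply the random terms by a fixed cutoff which vanishes near $\Gamma$ and equals $1$ outside $\mathcal T_0$. Let $u$ be the sum of all the terms.

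In fixed neighborhoods $\mathcal U$ of the circles, at the scale of their cells, $u$ is harmonic. The circles belong to $\mathcal S(u)$. Let $\Theta(x)$ be the largest exponent of the terms present at $x$. The new cutoffs also vary only where the terms they multiply are exponentially dominated. Hence
\begin{equation}\label{eq:upper}
|\nabla^ju|\le C_j\tau^{C_j}e^\Theta,\qquad|\nabla^j\Delta u|\le C_j\tau^{C_j}e^{\Theta-c\tau^\delta}.
\end{equation}

\smallskip
\noindent\textbf{Step 4.} We show that, for some choice of the coefficients,
\begin{equation}\label{eq:lower}
|u|+|\nabla u|\ge\tau^{-C}e^\Theta\qquad\text{on }\overline{B_2}\setminus\mathcal U .
\end{equation}
This holds wherever the planted exponent exceeds all random exponents by $C'\log\tau$, with $C'$ large, because $\nabla H\ne0$ off $\Gamma$. That region includes the copies of $\mathcal T_0\setminus\mathcal U$.

At any other point, some group of six random terms has cutoff $1$ and exponent at least $\Theta-C'\log\tau$. By Lemma \ref{lem:patch}, the probability that $|u|+|\nabla u|\le se^\Theta$ at this point is at most $\tau^Cs^4$. Take a net of mesh $\tau^{-M}$ in this region, which has $O(\tau^{3M})$ points, and let $s=\tau^{C''-M}$. For large $M$, with positive probability, $|u|+|\nabla u|>se^\Theta$ at all points of the net. The function $\Theta$ is $\tau^C$-Lipschitz, so \eqref{eq:upper} extends the bound to the whole region if $C''$ was chosen large. This proves \eqref{eq:lower}.

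\smallskip
\noindent\textbf{Step 5.} Define $b=0$ and $c=0$ on $\mathcal U$, and elsewhere
\[
b=\frac{\Delta u\,\nabla u}{u^2+|\nabla u|^2},\qquad c=\frac{u\,\Delta u}{u^2+|\nabla u|^2}.
\]
These functions are smooth, and $\Delta u=b\cdot\nabla u+cu$. By \eqref{eq:upper} and \eqref{eq:lower} they tend to $0$ in $C^\infty$. Since $|\Theta|\le C\tau$, the same bounds give $\cN(u,\nabla u)\le C\tau$. Step 1 gives the lower bound for $\mathcal S(u)$, with any $\eps_0<\alpha(1-\delta)-2$.

Finally, in any dimension, let $s_0$ be a constant unit spinor and put $\psi=(\tau^{-1}u+\gamma(\nabla u))s_0$. The spinors $s_0,\gamma(e_1)s_0,\dots,\gamma(e_n)s_0$ are orthonormal for the real inner product. So $\tau^{-1}u$ and the $\p_ju$ are the components of $\psi$, and $\cZ(\psi)=\mathcal S(u)$. Moreover,
\[
\D\psi=\big(\tau^{-1}\gamma(\nabla u)-b\cdot\nabla u-cu\big)s_0=V\psi,
\]
where $V$ is real-linear with coefficients $\tau^{-1}$, $b$ and $\tau c$. These tend to $0$ in $C^\infty$.
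\end{proof}

\end{document}
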